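\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Blow-up for the Boltzmann equation]{Finite-time blow-up for the three-dimensional periodic Boltzmann equation with a bounded collision kernel}
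\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a smooth collision kernel $\mathbf B\ge1$, equal to the constant kernel for large relative velocities, for which the elastic Boltzmann equation on $\T^3$ develops a singularity from nonnegative, smooth, compactly supported data. The blow-up is asymptotically self-similar, and the mass density grows like $(T-t)^{-1}$. The proof uses no imploding solution of the Euler equations. It is based on converging beams that cool each other by evaporation.
\end{abstract}
\maketitle

\section{Introduction}
A rarefied gas is described by its phase space density $f(t,x,v)\ge0$. We consider the periodic Cauchy problem
\begin{equation}\label{B}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f_0,\qquad (x,v)\in\T^3\times\R^3,
\end{equation}
where
\[
Q(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}\mathbf B(v-v_*,\omega)\,[f(v')g(v_*')-f(v)g(v_*)]\,d\omega\,dv_*,
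\]
$v'=v-(\omega\cdot z)\omega$, $v_*'=v_*+(\omega\cdot z)\omega$ and $z=v-v_*$. The kernel $\mathbf B\ge0$ depends only on $|z|$ and $|z\cdot\omega|$. For every such kernel the equation is Galilean invariant, conserves mass, momentum and energy, and satisfies the $H$-theorem.

The local theory for the constant kernel $\mathbf B\equiv1$ has recently been developed by dispersive methods. On $\R^d$, Chen, Denlinger and Pavlovi\'c \cite{CDP} reached the Sobolev regularity $s>\frac{d-1}2$, and Chen and Holmer \cite{CH} showed that this is the threshold for $d=3$. On $\T^d$, Ba\c sako\u glu, Sun, Tzvetkov and Wang \cite{BSTW} proved local well-posedness in $L^{2,r}_vH^s_x$ for $s>\frac d2-\frac14$ and $r>\frac d2$. The question behind this theory is whether regular solutions last forever. For general large data one only has the renormalized solutions of DiPerna and Lions \cite{DL}.

Singularities are known to form if the equation is altered, for instance by deleting the loss term \cite{ACI}. For the unaltered equations, Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCG} lifted a smooth Euler implosion to the Landau equation with very hard potentials. Jiang, Shao, Wei, Zhang and Zhou \cite{JSW} did so for the cut-off Boltzmann equation with kernels of size $|z|^\gamma$, $\sqrt3<\gamma\le2$. Their theorem is the closest earlier result. The growth of the kernel, faster than that of hard spheres, is essential there. Indeed, Golding, Henderson and Silvestre \cite{GHS} showed that the known smooth Euler implosions cannot be lifted in this way when $\gamma<\sqrt3$, and they left open the possibility of a genuinely kinetic mechanism.

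We exhibit such a mechanism. It works for a kernel that is bounded above and below, and it does not need the temperature to become unbounded. The kernel is designed for the purpose, in the spirit of Tao's averaged Navier--Stokes equation \cite{Tao}, but the result is a true Boltzmann equation with Grad's cut-off. Two further ideas are borrowed. One is evaporative cooling, from atomic physics \cite{Hess,LRW}. The other is the use of homoenergetic equations, going back to Galkin and Truesdell; see \cite{JNV}.

\subsection{Notation}
We write $w=(w_\perp,w_3)\in\R^2\times\R$. We mostly describe collisions by $\sigma=(v'-v_*')/|z|$ and by the angle $\vartheta$ between $z$ and $\sigma$. Thus
\[
|v'-v|=|z|\sin\tfrac\vartheta2,\qquad |v_*'-v|=|z|\cos\tfrac\vartheta2 .
\]
The measure $B(|z|,\vartheta)\,d\sigma$ corresponds to $\mathbf B=2B\sin\frac\vartheta2$. We call $B$ \emph{admissible} if it is smooth, vanishes to infinite order at $z=0$, and has compact support in $[0,\infty)\times(0,\frac\pi2)$.

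We have $Q(f,g)=Q^+(f,g)-f\nu(g)$. Here $\nu$ is the convolution with the first of the following functions of $r=|z|$, and $\tilde\nu,\hat\nu$ denote the convolutions with the other two:
\[
\int B(r,\vartheta)\,d\sigma,\qquad
\int B\Big(\frac r{\cos\frac\vartheta2},\vartheta\Big)\frac{d\sigma}{\cos^3\frac\vartheta2},\qquad
\int B\Big(\frac r{\sin\frac\vartheta2},\vartheta\Big)\frac{d\sigma}{\sin^3\frac\vartheta2}.
\]
The changes of variables of the cancellation lemma \cite{ADVW} give
\begin{equation}\label{canc}
Q^+(1,g)=\tilde\nu(g),\qquad Q^+(f,1)=\hat\nu(f),\qquad \int Q^+(f,g)=\int f\nu(g)=\int g\nu(f).
\end{equation}
Carleman's representation \cite{Car} reads
\begin{equation}\label{carl}
Q^+(f,g)(v)=\iint\frac{4B}{|z|}\,\delta_0(a\cdot a_*)f(v+a)g(v+a_*)\,da\,da_* .
\end{equation}
Hence, if $B$ is admissible and $F$ is continuous, then $Q^+(F,h)$, $Q^+(h,F)$ and $F\nu(h)$ are locally equicontinuous as $h$ ranges over a bounded subset of $L^\infty$. Let $\Pi(f)$ be the supremum of the integrals of $f\ge0$ over planes. If $B\le\Gamma|z|$, then
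\begin{equation}\label{plane}
\Pi(Q^+(f,g))\lesssim\Gamma\|f\|_1\|g\|_1,\qquad \|Q^+(f,g)\|_\infty\lesssim\Gamma\,\Pi(f)\Pi(g).
\end{equation}
The first bound is Archimedes' theorem on spherical zones. The second follows from \eqref{carl} and $\int f(v+a)|a|^{-1}da\le2\Pi(f)$.

\subsection{Function Spaces}
$C_b$ and $C_0$ are the spaces of continuous functions that are bounded, respectively vanish at infinity. Functions of $w$ or $\eta$ are invariant under the isometries that fix the $e_3$-axis pointwise. Transport equations are understood along characteristics. We set
\[
\cT=1+w_\perp\cdot\nabla_{w_\perp},\qquad \mathbf e(\eta)=\br\eta^{-100},\qquad Y=\{g:\ g/\mathbf e\in C_0\},\quad\|g\|=\|g/\mathbf e\|_\infty .
\]
We use three elementary principles.
\begin{itemize}
\item[(P1)] \emph{Comparison.} Suppose that $\nu$ and $K$ are bounded, $|Kh|\le\bar K|h|$ with $\bar K$ positive, and $(\cT+\nu-\bar K)E\ge cE$. Then $\cT+\nu-K$ has an inverse of norm at most $1/c$ for the norm $\|h/E\|_\infty$.
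\item[(P2)] \emph{Newton's method.} Let $N_n$ be maps between Banach spaces whose second derivatives are uniformly bounded near $x_n$, with $N_n(x_n)\to0$. If $N_n'(x_n)$ is Fredholm of index zero and uniformly bounded below, then $N_n$ has a zero at distance $o(1)$ from $x_n$, at which $N_n'$ is invertible.
\item[(P3)] \emph{Negative parts.} If $(\cD+\nu(F))F=Q^+(F,F)$ for a transport operator $\cD$, then $F_-=\max(-F,0)$ satisfies
\[
(\cD+\nu(F))F_-\le 1_{\{F<0\}}\big[Q^+(|F|,F_-)+Q^+(F_-,|F|)\big].
\]
\end{itemize}

\subsection{Main Result}
If $\mathbf B$ is bounded and $m>3$, then $Q$ is bounded on $\br v^{-m}L^\infty$. Indeed, for fixed $\omega$ the gain term of the constant kernel is a line integral times a plane integral, and $\int_{\mathbb S^2}\br{v\times\omega}^{1-m}\br{v\cdot\omega}^{2-m}d\omega\lesssim\br v^{-m}$. Hence a datum $0\le f_0\in C_c^\infty$ has a unique local solution, which stays smooth and nonnegative as long as $\br v^4f$ is bounded.

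\begin{theorem}\label{main}
There is $0\le\mathbf B_1\in C_c^\infty(\R^3\times\mathbb S^2)$, depending only on $|z|$ and $|z\cdot\omega|$, such that the following holds for $\mathbf B=1+\mathbf B_1$. There are $0\le f_0\in C_c^\infty(\T^3\times\R^3)$ and $T<\infty$ such that the solution of \eqref{B} is smooth on $[0,T)$, satisfies $\br v^4f\lesssim(T-t)^{-1}$, and
\[
(T-t)f\big(t,(T-t)\xi,v\big)\longrightarrow\cF(\xi,v)>0\qquad\text{as }t\to T,
\]
locally uniformly on $\R^6$. In particular $\|\int f(t)\,dv\|_{L^\infty_x}\sim(T-t)^{-1}$, and $\|f(t)\|_{L^2_vH^s_x}\to\infty$ for every $s>\frac12$.
\end{theorem}

\begin{Remark}
The perturbation $\mathbf B_1$ is large. We do not settle the regularity problem for $\mathbf B\equiv1$ itself or for hard spheres. The theorem shows that no argument valid for all smooth kernels comparable to the constant one can prove global regularity. The proof also gives data with arbitrarily small mass and energy.
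\end{Remark}

Consider a spherical shell moving to the origin at high speed. In the time $s=-\log(\text{radius})$, its rescaled velocity distribution formally solves
\begin{equation}\label{H}
\partial_sF=\cH(F):=-\cT F+Q(F,F).
\end{equation}
Focusing multiplies the mass by $e^s$, but it also stretches $w_\perp$, so small solutions decay. We need an equilibrium of \eqref{H}, describing the shell that collapses. We also need an orbit from this equilibrium to $0$, describing the neighbouring shells. These will be labelled by $y$, with $|y|=e^s$, and smoothness in $y$ requires the orbit to leave along an eigenvector with an integer eigenvalue.

\begin{Definition}
Let $\cH_q(F)=-\cT F+\cQ_q(F,F)$, where $\cQ_q$ is bilinear and depends affinely on $q\in\R^2$. Write $\cL=\cH_q'(F_0)$. A triple $(F_0,F_2,q)$ is \emph{regular} if
\begin{itemize}
\item[$(a)$] $\cH_q(F_0)=0$ and $(\cL-2)F_2=0$;
\item[$(b)$] the linearization of $(a)$ in $(F_0,F_2,q)$ has a kernel of dimension at most two;
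\item[$(c)$] $j-\cL$ is injective for $j=1$ and for all integers $j\ge3$.
\end{itemize}
Its \emph{orbit} is the even solution $F(y)=F_0+y^2F_2+\cdots$ of $y\partial_yF=\cH_q(F)$ that is analytic near $y=0$.
\end{Definition}

The two dimensions in $(b)$ come from translations in $w_3$ and multiples of $F_2$. We remove them by two \emph{normalizations}. These are linear conditions on $q$ and on finitely many point values of $F_0,F_2$, chosen to be injective on that kernel.

\subsection{Organization of the paper}
Section \ref{S2} constructs a regular triple for a system of four beams. In Section \ref{S3} we realize this system by an admissible kernel and prove that the orbit tends to $0$. Section \ref{S4} turns the orbit into a self-similar solution and proves Theorem \ref{main}. The main parameters are fixed in the order $\beta,A,D,V,\varepsilon$, and constants may depend on those already fixed.

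\section{The Four-Beam System}\label{S2}
Fix a smooth $b(\vartheta)\ge0$, supported in $[\frac\pi4,\frac\pi3]$, with $\int b\,d\sigma=1$. Let $0\le\phi\le1$ be smooth, flat at $0$, positive elsewhere, and equal to $1$ outside a small neighbourhood of $0$. Let $Q_\phi$ have the kernel $\phi(|z|)b(\vartheta)$. Let $P$ be the convolution in $\eta_\perp$ with a smooth radial probability density supported in an annulus. Put $\cP=\varkappa(P-1)$, where $\varkappa$ times the second moment of this density equals $3$. With $(\Phi\star G)(\eta)=\int\Phi(\eta_3-\eta_3')G(\eta')d\eta'$, define for $G=(G^1,\dots,G^4)\in Y^4$
\begin{equation}\label{model}
\cH^i_q(G)=-\cT G^i+AQ_\phi(G^i,G^i)-\sum_j(\Phi_{ij}\star G^j)G^i+\sum_j(\Psi_{ij}\star G^j)\cP G^i .
\end{equation}
The coefficients are smooth, nonnegative and constant near infinity, with $\Phi_{ji}(x)=\Phi_{ij}(-x)$ and $\Psi_{ji}(x)=\Psi_{ij}(-x)$. The last two terms model evaporation and heating. We call $\{i,j\}$ a \emph{cross pair} if $i\le2<j$, and we set
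\[
I(G)=\int(G^1+G^2-G^3-G^4).
\]
The aim of this section is the following result.

\begin{theorem}\label{T2}
One can choose the coefficients and $y_0>0$ so that, for arbitrarily large $A$, the system \eqref{model} has a regular triple $(G_0,G_2,q)$ whose orbit exists for $|y|\le y_0$ and satisfies $I(G(y_0))>0$. The $G_0^i$ are positive and are $O(A^{-1})$-close in $Y$ to fixed Maxwellians. For cross pairs, $\Phi_{ij}$ and $\Psi_{ij}$ have positive lower bounds. All other coefficients vanish, except $\Phi_{34}=\Phi_{43}$.
\end{theorem}

\subsection{The coefficients and the moment equations}
For $\Theta>0$, let $\bar\Phi(\Theta)$ be the mean of $\Phi$ under the centred Gaussian of variance $\Theta$. At $\Theta=2$, the logarithmic $\Theta$-derivative of the Gaussian density is $(x^2-2)/8$. Using a pair of bumps plus a small constant, we can therefore choose even positive $\Phi,\Psi$ such that, at $\Theta=2$,
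\[
\bar\Phi=1,\qquad\bar\Phi'=4,\qquad\bar\Psi=\tfrac43,\qquad\bar\Psi'-\tfrac23\bar\Phi''=\tfrac{11}9 .
\]
Here Jensen's inequality gives $\bar\Phi''>0$, so the required value of $\bar\Psi'$ is positive. Take an even $\Psi^{\rm e}\in C_c^\infty$ with $\bar\Psi^{\rm e}(2)=0$ and $(\bar\Psi^{\rm e})'(2)=1$. An odd $\Psi^{\rm o}\in C_c^\infty$ will be chosen in Lemma \ref{drift}. For a small fixed $\lambda>0$, define symmetric weights on the cross pairs by
\[
c_{13}=\tfrac{1+2\lambda}3,\qquad c_{14}=c_{23}=\tfrac{1-\lambda}3,\qquad c_{24}=\tfrac{2+\lambda}6 .
\]
For cross pairs put $\Phi_{ij}=c_{ij}\Phi$ and $\Psi_{ij}=c_{ij}(\Psi+q_1\Psi^{\rm e})$. Then add $q_2\Psi^{\rm o}$ to $\Psi_{14}$ and subtract it from $\Psi_{41}$. Finally put $\Phi_{34}=\beta\Phi^\sharp$, where $\beta>0$ is small and $\Phi^\sharp\ge0$ is a nonzero even function supported in $x_0\le|x|\le x_0+1$, with $x_0\ge2$.

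Let $\cM_U$ be the four Maxwellians with masses, axial velocities and temperatures $U=(\rho_i,u_i,\theta_i)_i$. Let $\Lambda_{ij}$ and $H_{ij}$ be the means of $\Phi_{ij}$ and $\Psi_{ij}$ under the Gaussian of mean $u=u_i-u_j$ and variance $\Theta=\theta_i+\theta_j$. The moments of $\cH_q(\cM_U)$ define a vector field $\dot U=X(U,q)$:
\begin{equation}\label{ode}
\begin{gathered}
\dot\rho_i=\rho_i\Big(1-\sum_j\rho_j\Lambda_{ij}\Big),\qquad
\dot u_i=-\theta_i\sum_j\rho_j\partial_u\Lambda_{ij},\\
\dot\theta_i=\tfrac43\theta_i+\sum_j\rho_j\big(H_{ij}-\tfrac23\theta_i^2\partial_\Theta\Lambda_{ij}\big).
\end{gathered}
\end{equation}
It satisfies the identity
\begin{equation}\label{recip}
\sum_i\rho_i\theta_i^{-1}\dot u_i=0 .
\end{equation}
When $q_2=0$, everything commutes with $\eta_3\mapsto-\eta_3$. We call $(\rho,\theta,q_1)$ the even variables and $(u,q_2)$ the odd ones.

\begin{lemma}\label{Lode}
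For small $\beta>0$ there are $q=(O(\beta),0)$ and an equilibrium with $u=0$ having the following properties. The only eigenvalues of $X'$ that are nonnegative integers are $0$ and $2$, and both are simple. The eigenvector of $0$ is the common translation of the $u_i$. The eigenvector of $2$ is even, and this eigenvalue has nonzero derivative in $q_1$. As $\beta\to0$, the equilibrium tends to $\rho=(1,2,1,2)$, $\theta_i=1$, and the temperature components of the last eigenvector, suitably normalized, all tend to $1$.
\end{lemma}
\begin{proof}
For $\beta=0$ the stated point is an equilibrium for every $q_1$. The matrix $(c_{ij}\rho_j)$ has the eigenvalues $p=\pm1,\pm\lambda$. On the corresponding eigenspaces, $X'$ acts on $u$ by $-8(1-p)$, and on $(\log\rho,\theta)$ by
\[
\begin{pmatrix}-p&-4(1+p)\\-\frac43p&-4+(1+p)(\frac{11}9+q_1)\end{pmatrix}.
\]
Let $q_1=0$. For $p=1$ the eigenvalues are $2$ and $-\frac{41}9$, and the first moves with $q_1$ at nonzero speed. For $p=\pm\lambda$ they are $\frac{23}{25}p+O(p^2)$ and $-\frac{25}9+O(p)$. For $p=-1$ they are $1$ and $-4$, and the eigenvector of $1$ is $(15,4)$.

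By the implicit function theorem, it only remains to see that the eigenvalue $1$ moves when $\beta>0$. We have $\dot I=I+2\beta J$ with $J=\rho_3\rho_4\bar\Phi^\sharp(\theta_3+\theta_4)$. So an eigenvector with eigenvalue $1$ annihilates $dJ$. The limiting eigenvector does not, since it changes $\rho_3,\rho_4,\theta_3,\theta_4$ in the same direction and $(\bar\Phi^\sharp)'(2)>0$.
\end{proof}

By \eqref{recip}, the parameter $q_2$ cannot produce a common drift of the beams at the level of \eqref{ode}. It does so at order $A^{-1}$, because of the next lemma. Let $\mu$ be the standard Maxwellian and $L_\cM=Q_\phi(\cM,\cdot)+Q_\phi(\cdot,\cM)$.

\begin{lemma}\label{drift}
Let $a=\Phi\star\mu$ and $\psi=\Psi^{\rm o}\star\mu$. One can choose $\phi$, $P$ and $\Psi^{\rm o}$ so that
\[
\Gamma_0:=\int(\eta_3a-a')\,L_\mu^{-1}(\psi\,\cP\mu)\,d\eta\ne0 .
\]
\end{lemma}
\begin{proof}
The function $\psi\cP\mu$ has zero mass, momentum and energy. By continuity in $L^2(\mu^{-1})$, it suffices to treat the limiting case $\phi=1$, $\cP=\frac34\Delta_\perp$, $\psi=\eta_3$. Put $h_1=\eta_3^3-3\eta_3$ and $h_2=\eta_3(|\eta_\perp|^2-2)$. Then $\psi\cP\mu=\frac34h_2\mu$, and the component of Hermite degree three of $\eta_3a-a'$ is $\bar\Phi'(2)h_1=4h_1$.

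By the explicit diagonalization for Maxwell molecules \cite{Bob}, $-L_\mu$ has the eigenfunctions $(h_1+h_2)\mu$ and $(2h_1-3h_2)\mu$. Their eigenvalues are $2l$ and $\frac92l$, where $l=\int b\sin^2\frac\vartheta2\cos^2\frac\vartheta2\,d\sigma$, and their squared norms are $10$ and $60$. Therefore $\Gamma_0=-\frac{36}5\big(\frac1{2l}-\frac2{9l}\big)\ne0$.
\end{proof}

\subsection{Fast thermalization}
We have $Q_\phi^+(\mathbf e,\mathbf e)\lesssim\mathbf e$, by \eqref{canc} and $\max(|v'|,|v'_*|)\ge|v|/\sqrt2$. For $0\le g\in Y$,
\begin{equation}\label{tail}
\limsup_{|\eta|\to\infty}\frac{Q^+_\phi(\mathbf e,g)+Q_\phi^+(g,\mathbf e)}{\mathbf e}\le\|g\|_1\int b\,(\cos^{97}\tfrac\vartheta2+\sin^{97}\tfrac\vartheta2)\,d\sigma\le10^{-3}\|g\|_1 .
\end{equation}
To see this, we may assume by density that $g$ has compact support. The argument of $\mathbf e$ then has length $|\eta|/\cos\frac\vartheta2+O(1)$ in the first term and $|\eta|/\sin\frac\vartheta2+O(1)$ in the second, and we change variables as in \eqref{canc}.

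Let $Y^\perp\subset Y$ consist of the functions with zero mass, momentum and energy. Let $\PP=1-\PP^\perp$ be the projection along $Y^\perp$ onto the tangent space of the Maxwellians at $\cM$. Integration by parts shows that $\PP\cT$ is bounded. The splitting in the next proof is of the type used in \cite{GMM}.

\begin{lemma}\label{res}
Let $\cM$ range over a compact set of Maxwellians, let $A$ be large and let $j\ge0$. For $S\in Y^\perp$, the equation $(j+\PP^\perp\cT-AL_\cM)g=S$ has a unique solution in $Y^\perp$, and $\|g\|\lesssim\|S\|/(A+j)$. For $j=0$, we have $Ag\to-L_\cM^{-1}S$ as $A\to\infty$.
\end{lemma}
\begin{proof}
Write $L_\cM=-\nu+K_1+K_2$. Here $\nu=\nu(\cM)\gtrsim1$, and $K_2$ is the integral part of $L_\cM$ multiplied by a cut-off to a large ball. Then $K_2$ is compact. By \eqref{tail}, $|K_1|\mathbf e\le\frac\nu2\mathbf e$. By energy conservation and dominated convergence, also $|K_1|\cM^{2/3}\le\frac\nu2\cM^{2/3}$. Since $\cT\mathbf e\ge-100\mathbf e$, (P1) shows that
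\[
\mathcal R=\big(\nu+A^{-1}(j+\cT)-K_1\big)^{-1}
\]
has norm $\lesssim A/(A+j)$. Our equation is equivalent to
\[
g=\mathcal R\big(K_2g-\PP g+A^{-1}\PP\cT g+A^{-1}S\big),\qquad g\in Y,
\]
because the latter forces $(j+A)\PP g=0$. The Fredholm alternative applies, so only the bound needs proof. It is clear when $j/A$ is large.

If the bound fails otherwise, there is a sequence with $A\to\infty$, $j/A\to l$, $\|g\|=1$ and $A^{-1}S\to0$. Along a subsequence, $K_2g$ converges and $\mathcal R\to(\nu+l-K_1)^{-1}$ strongly. Thus $g$ converges to a nonzero element of $Y^\perp$ with $L_\cM g=lg$. The Neumann series for $(\nu+l-K_1)^{-1}$ gives $|g|\lesssim\cM^{2/3}$. This contradicts the linearized $H$-theorem in $L^2(\cM^{-1})$. The same compactness argument proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\textbf{Step 1: reduction to moments.} Write $G=\cM_U+g$ with $g\in(Y^\perp)^4$. By Lemma \ref{res}, the equation $\PP^\perp\cH_q(G)=0$ has a unique small solution $g(U,q)$, which is $O(A^{-1})$ together with its derivatives. The remaining equation is $X(U,q)+O(A^{-1})=0$, with the error measured in $C^2$.

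Similarly, write $h=\partial_U\cM_U\,W+h^\perp$. The equation $(j-\cL)h=S$ determines $h^\perp$ from $W$ and $S$, and
\begin{equation}\label{LS}
\|h^\perp\|\lesssim A^{-1}(|W|+\|\PP^\perp S\|),\qquad
|(j-X')W|\lesssim A^{-1}|W|+\|h^\perp\|+\|\PP S\| .
\end{equation}
For $S=0$, the reduced matrix is $j-X'+O(A^{-1})$ in $C^1(U,q)$. Lemma \ref{Lode} and the implicit function theorem now give an even solution of $(a)$ with $q_2=0$. They also give $(c)$, and show that the even part of the kernel in $(b)$ is one-dimensional.

\textbf{Step 2: the odd part of $(b)$.} On odd functions $2-\cL$ is invertible. It is thus enough to show that $h=0$ and $\dot q_2=0$ whenever $h$ is odd, $\int\eta_3h^1=0$, and
\begin{equation}\label{odd}
\cL h+\dot q_2\,\partial_{q_2}\cH_q(G_0)=0 .
\end{equation}
The function $\partial_{q_2}\cH_q(G_0)$ has zero moments. So \eqref{LS} gives $|W|+\|h^\perp\|\lesssim|\dot q_2|/A$, and we may suppose $\dot q_2=1$. Let $A\to\infty$ and then $\beta\to0$. By Lemma \ref{res},
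\[
Ah^\perp\to(-\rho_4,0,0,\rho_1)\,L_\mu^{-1}(\psi\cP\mu).
\]
Apply the functional $S\mapsto A\sum_i\theta_i^{-1}\int\eta_3S^i$ to \eqref{odd}. By \eqref{recip}, the contribution of $W$ is $O(|W|)\to0$. The function $h^\perp$ contributes only through the evaporation term. Since $\int\eta_3'\Phi(\eta_3-\eta_3')\mu(\eta')d\eta'=-a'$, this contribution has the same limit as $-A\sum_i\int(\eta_3a-a')h^{\perp,i}$, namely $(\rho_4-\rho_1)\Gamma_0\ne0$. This is a contradiction for small $\beta$ and large $A$.

\textbf{Step 3: the orbit.} The coefficients of $G(y)=\sum_{j\text{ even}}y^jG_j$ solve
\begin{equation}\label{series}
(j-\cL)G_j=\sum_{0<i<j}\cQ_q(G_i,G_{j-i}),\qquad j\ge4 .
\end{equation}
The term $AQ_\phi$ has zero moments. Hence \eqref{LS} bounds $(j-\cL)^{-1}\cQ_q$ by a constant independent of $j$, $x_0$, small $\beta$ and large $A$. Comparing with the Catalan numbers, we find that the series converges and is bounded on a complex disc, with radius and bound independent of these parameters. Fix $y_0$ small in terms of them.

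For $|y|\le y_0$, write $G(y)=\cM_{U(y)}+g(y)$. Lemma \ref{res} gives $\|g\|\lesssim A^{-1}+\|g\|^2$, so $g=O(A^{-1})$. Let $J(y)=\int(\Phi^\sharp\star G^4)G^3$. We have $y\partial_yI=I+2\beta J$ exactly, and $I$ is even. Therefore
\[
\frac{I(G(y_0))}{2\beta}=-J(0)+y_0\int_0^{y_0}\frac{J(y)-J(0)}{y^2}\,dy .
\]
Let $A\to\infty$ and then $\beta\to0$, along subsequences for which the bounded analytic functions $U$ and $J$ converge. In the limit, $J=\rho_3\rho_4\bar\Phi^\sharp(\theta_3+\theta_4)$, $\theta_i=1+y^2+O(y^4)$ and $\rho_i=\rho_i(0)+O(y^2)$. It follows that $J(y)\ge J(0)\exp((cx_0^2-C)y^2)$ on $[0,y_0]$, with $c,C$ independent of $x_0$. So $I(G(y_0))>0$ if we take $x_0$ large, then $\beta$ small, then $A$ large.

\textbf{Step 4: positivity.} The negative part $u$ of $G_0^i$ vanishes on a ball whose radius tends to infinity with $A$. By (P3) and \eqref{tail}, $(\cT+A\nu-C)u\le(\frac12A\nu+C)\|u\|\mathbf e$. Hence $u=0$.

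Suppose that $G^i_0>0$ on a centred ball of radius $r\ge10$. Collisions with $|z|=1$ make the gain term positive on the ball of radius $r+\frac1{10}$, so $G_0^i$ is positive there too. By induction $G_0^i>0$ everywhere.
\end{proof}

\section{The Collision Kernel}\label{S3}
We now fix a large $A$ as in Theorem \ref{T2} and prove the following.

\begin{theorem}\label{T3}
There is an affine family of admissible kernels $B_q$ for which \eqref{H} has a regular triple $(F_0,F_2,q_0)$ in $C_b$, with $B_q\ge0$ for $q$ near $q_0$. Its orbit exists for all $y\in\R$, is positive, and satisfies $\partial_y^jF\in C_0(\R\times\R^3)$ for every $j\ge0$.
\end{theorem}

For large $D$, put
\[
M=\log^2D,\quad\alpha=M^{-20},\quad\epsilon=\alpha^8,\quad\delta=MD^{-3},\quad R=\delta^{-1/100}\le D^{0.03},\quad\Delta=D^{0.04}.
\]
The beams are placed at $(p_1,\dots,p_4)=(0,1,4,6)De_3$, so that the six distances $D_{ij}=|p_i-p_j|$ are distinct. Write $d(w)=\min_i|w-p_i|$. Let $\chi$ and $\zeta$ be smooth cut-offs. The first equals $1$ on $[-1.005,1.005]$ and is supported in $[-1.01,1.01]$. The second equals $1$ on $[\frac1{30},5]$ and is supported in $[\frac1{40},6]$. Define $B_q=B_t+B_e+B_h+B_a$ by
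\begin{align*}
B_t&=A\phi(|z|)\chi(|z|/R)\,b(\vartheta),&
B_e&=\sum_{i>j}\Phi_{ij}(|z|-D_{ij})\chi\big(\tfrac{|z|-D_{ij}}\Delta\big)b(\vartheta),\\
B_a&=\epsilon\,\zeta\big(\tfrac{|z|}{MD}\big)b_\alpha(\vartheta),&
B_h&=\varkappa\sum_{i>j}\Psi_{ij}(|z|-D_{ij})\chi\big(\tfrac{|z|-D_{ij}}\Delta\big)b_{ij}(\vartheta).
\end{align*}
In $B_e$ we replace $\Phi_{21}=0$ by the constant $\epsilon$. The functions $b_\alpha$ and $b_{ij}$ are smooth probability densities on the sphere. The first is supported in $\alpha\le\vartheta\le2\alpha$. Under the second, $D_{ij}\sin\frac\vartheta2$ is distributed like the length of a jump of $P$.

The first three parts of $B_q$ produce thermalization, evaporation and heating. The part $B_a$ is negligible near the equilibrium, and it will absorb the beams later on the orbit. The definitions give the following bounds.
\begin{itemize}
\item[(E1)] The kernels of $\nu_e,\nu_h,\tilde\nu_h$ are $O(1)$ and are supported in the shells $||z|-D_{ij}|\le2\Delta$. That of $\tilde\nu_h-\nu_h$ is $O(D^{-1})$. Those of $\tilde\nu_e,\hat\nu_e$ are $O(\Delta/D)$ and are supported in $|z|\le7D$. All of these, and the kernels of $\nu_t,\tilde\nu_t,\hat\nu_t$, have $L^1$ norm $O(D^2\Delta)$.
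\item[(E2)] The kernels of $\nu_a,\tilde\nu_a$ are $O(\epsilon)$, are supported in $|z|\le6MD$, and differ by $O(\epsilon\alpha^2)$. That of $\hat\nu_a$ is $O(\epsilon\alpha^{-3})$ and is supported in $|z|\le6\alpha MD$.
\end{itemize}

The next lemma says that evaporated particles are spread over a volume $D^3$.

\begin{lemma}\label{cross}
Let $g(s)\ge0$ be supported in $\{d\le\Delta\}$, with mass $m_i(s)$ near $p_i$. Assume that $g$ is independent of $s$, or that $(\partial_s+\cT)g\ge-D^{1/2}g$. Then the integral of $Q_e^+(g,g)$ along a characteristic of $\partial_s+\cT$, over a time interval, is at most
\[
CD^{-3}\sup_s\sum_{i>j}\|\Phi_{ij}\|_\infty m_i(s)m_j(s),
\]
where the supremum is taken over that interval. Moreover, $Q_e^+(g,g)$ is supported in $|w_\perp|\ge0.3D$.
\end{lemma}
\begin{proof}
Two unit masses near $p_i$ and $p_j$ produce a measure of surface density $O(\|\Phi_{ij}\|_\infty D^{-2})$ on a zone of their collision sphere. On this zone $|w_\perp|\ge0.3D$, so characteristics cross it with normal speed $\gtrsim D$. This proves the claim for stationary $g$.

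In the other case, a characteristic meets these zones only during $O(1)$ time intervals of length $O(\Delta/D)$. On each interval, $g$ is at most twice the free backward transport of its final value. The colliding masses then move with speed $O(\Delta)\ll D$, and the same computation applies.
\end{proof}

\subsection{Embedding the beams}
Let $X_D$ be $C_b$ with the norm $\|F/E\|_\infty$, where $E=\max(\br d^{-100},\delta)$. Put $\iota G=\sum_iG^i(\cdot-p_i)$ and $F^\circ=\iota G_0$.

\begin{lemma}\label{embed}
For large $D$, equation \eqref{H} has a regular triple in $X_D$ with a nonnegative orbit on $|y|\le y_0$. As $D\to\infty$, its parameter tends to that of Theorem \ref{T2}, and $F(y)-\iota G(y)\to0$ in $X_D$, uniformly in $y$.
\end{lemma}
\begin{proof}
\textbf{Step 1: consistency.} On $\{\br d\le R\}$ we have $\nu(F^\circ)\gtrsim A$, and elsewhere $\cT E=E$. So $\cG_j=(j+\cT+\nu(F^\circ))^{-1}$ has norm at most $1/(1+j)$. The functions $Q_t^+(E,E)$, $Q_h^+(E,E)$ and $E\nu(E)$ are $O(E)$. Split $E\le\br d^{-100}1_{d\le R}+\delta$. Then Lemma \ref{cross}, (E1) and (E2) give
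\begin{equation}\label{small}
\cG_0(Q_e^++Q_a^+)(E,E)\lesssim D^{-3}+\delta\big(\Delta/D+\delta D^2\Delta+\epsilon M^4+\epsilon\alpha^{-3}\big)=o(\delta).
\end{equation}
Thus $\cG_jQ$ is uniformly bounded on $X_D$. Moreover, for $G,G'\in Y^4$,
\begin{equation}\label{cons}
\cG_j\big[Q(\iota G,\iota G')-\iota\cQ_q(G,G')\big]\to0\quad\text{in }X_D ,
\end{equation}
where $\cQ_q$ is the quadratic part of \eqref{model}. It suffices to check this for compact supports. There, $|z|-D_{ij}=\eta_3-\eta_3'+O(D^{-1})$ for $v=p_i+\eta$, $v_*=p_j+\eta'$ and $i>j$. The jumps of $B_h$ tend to the horizontal jumps of $P$. The remaining gain terms are covered by \eqref{small}.

\textbf{Step 2: a barrier.} Put
\[
\cK'h=Q_t^+(h,F^\circ)+Q_t^+(F^\circ,h)+Q_h^+(F^\circ,h)-F^\circ\nu(h),\qquad\cK=\chi(d/r)\cK',
\]
\[
\cA_j=j+\cT+\nu(F^\circ)-Q_h^+(\cdot,F^\circ)-(\cK'-\cK).
\]
We claim that, for a large fixed $r$ and all large $D$, (P1) applies to $\cA_0$ with $c=\frac12$.

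Since $G_0\in Y^4$, the last two terms of $\cK'E$ are together at most $E/4$ in absolute value for $d\ge r$.

Let $\br d\le R$. Then $-\cT E+Q_h^+(E,F^\circ)\le CE$, with $C$ independent of $A$. If also $d\ge r$, the thermal gain is at most $\frac12\nu_t(F^\circ)E$. This follows from the proof of \eqref{tail}: when one colliding velocity is at bounded distance from $p_i$, the other has $\br d\le1.02R$, where $E\le8\br d^{-100}$.

Let $\br d\ge R$. Then $\cT E=\delta$. Both velocities entering the thermal gain have $d\ge R/20$, so this gain is $O(\delta^2R^3)=o(\delta)$. By (E1), $Q_h^+(E,F^\circ)\le\delta\nu_h(F^\circ)+o(\delta)$. This proves the claim. The analogous operator $\cA_j^\infty$ for \eqref{model} is invertible on $Y^4$ for the same reason.

\textbf{Step 3: the triple.} By \eqref{small}, $j-\cH'(F^\circ)$ differs from $\cA_j-\cK$ by an operator that tends to zero in norm after composition with $\cG_j$, and hence after composition with $\cA_j^{-1}$. The operator $\cK$ maps the unit ball to functions that are supported in $\{d\le2r\}$ and equicontinuous uniformly in $D$. For the heating term this holds because, near $p_i$, it equals $\nu_h(h)PG_0^i+o(1)$. By \eqref{cons}, $\cA_j^{-1}\iota k-\iota(\cA_j^\infty)^{-1}k\to0$ for every $k\in Y^4$.

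We obtain the following property. If $h_D$ is bounded in $X_D$, $S\in Y^4$, and $\cG_j[(j-\cH'(F^\circ))h_D-\iota S]\to0$, then along a subsequence $h_D-\iota h\to0$, where $h\in Y^4$ solves the linearized equation $(j-\cL)h=S$ of \eqref{model}.

Compose the two equations in $(a)$ with $\cG_0$ and $\cG_2$, and add the normalizations. The linearized system is Fredholm of index zero. By the above property for $j=0,2$ and by $(b)$ for \eqref{model}, it is uniformly bounded below. Now \eqref{cons} and (P2) give $(a)$ and $(b)$. The same property gives uniformly bounded inverses in $(c)$ for bounded $j$. For large $j$ a Neumann series suffices.

\textbf{Step 4: the orbit.} The series \eqref{series} gives the orbit, and its convergence to $\iota G(y)$, on an interval $|y|\le y_1$ independent of $D$. Take $y_1$ small. Then $\|F(y)-F^\circ\|$ is small, and $F(y)>0$ on $\{d\le2r\}$. By (P3), Step 2 and \eqref{small}, $\sup_y\|F_-\|\le\frac12\sup_y\|F_-\|$. So $F\ge0$ there.

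Finally we solve \eqref{H} for the fixed time $\log(y_0/y_1)$. This preserves nonnegativity. Step 1 holds equally with the Duhamel integral of $\partial_s+\cT+\nu(F^\circ)$ in place of $\cG_0$, so Gronwall's inequality preserves the convergence.
\end{proof}

\subsection{Decay of the orbit}
Since $I>0$, beams 3 and 4 die out, and beams 1 and 2 grow. The particles that evaporate from them reach the range of $B_a$ after a delay $\log M$, and then destroy them.

\begin{lemma}\label{decay}
For large $D$, the solution of \eqref{H} that equals $F(y_0)$ at $s=0$ is global, and $\|F(s)\|_\infty\to0$.
\end{lemma}
\begin{proof}
Define $s_0$ and $s_1$ by $e^{s_0}=c_0/\epsilon$ and $s_1=s_0+\log M$, with $c_0$ a small constant. On $[0,s_1]$, $e^s$ is at most a power of $\log D$. Let $\cD=\partial_s+\cT+\nu(F)$ and $\Omega=\{d\le D^{0.035}\}$. We split $F=g+h$ and $h=h^0+h^1$ into nonnegative parts by
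\begin{align*}
\cD g&=1_\Omega S,& S&=Q_t^+(g,F)+Q_t^+(h,g)+Q_h^+(g,F),\\
\cD h^0&=\mathcal Nh^0,&\mathcal Nu&=Q_t^+(u,h)+(Q_e^++Q_h^++Q_a^+)(u,F),\\
\cD h^1&=\mathcal Nh^1+S',&S'&=(Q_e^++Q_a^+)(g,F)+1_{\Omega^c}S.
\end{align*}
The initial values are $g=F1_{d\le R}$, $h^0=F-g\lesssim\delta$ and $h^1=0$. In Steps 1--3 we work on a subinterval $[0,s_*]$ of $[0,s_1]$ on which
\begin{equation}\label{boot}
h\le D^{-2.99},\qquad h^0\le C_*\delta,
\end{equation}
and we improve both bounds. By (E1), each of the rates listed there, applied to $h$, is at most $D^{-0.9}$.

\textbf{Step 1: support and size of $g$.} By \eqref{canc},
\[
\frac d{ds}\int(g+h^1)=\int(g+h^1)+\int g\,\nu_t(h^0).
\]
So this mass is $O(e^s)$, and
\begin{equation}\label{nua}
\nu_a(F)+\tilde\nu_a(F)\lesssim\epsilon(e^s+M^4)\lesssim M .
\end{equation}
It follows that $\mathcal N1\le\nu(F)+o(1)$. Hence $\|h^0\|_\infty$ decreases, which improves its bound.

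In $S$, the function $g$ is evaluated within distance $2R$ of $w$, with total rate $O(e^s)$. Therefore $g\le\exp(Ce^s-e^{-s}d/R)$, the right side being a supersolution. So $1_{\Omega^c}S=O(D^{-10})$ in $L^1\cap L^\infty$. By its equation, $g$ is supported in $\{d\le\Delta/4\}$.

Next, $B_t+B_h\le D^2|z|$. Only the part of $F$ in $|w|\le13D$ enters $S$, and its mass is at most $D$. Drop the loss term and use the two estimates \eqref{plane} in turn. Since the flow maps planes to planes, we get $\Pi(g)\le D^5$ and then
\begin{equation}\label{poly}
\|g\|_\infty\le D^{13}.
\end{equation}

\textbf{Step 2: the masses.} The masses $m_i$ of $g$ near $p_i$ satisfy
\[
\dot m_i=m_i-\sum_jP_{ij}+O\big(\epsilon(e^s+M^4)m_i+D^{-10}\big).
\]
Here $P_{ij}=P_{ji}\ge0$ is the number of $B_e$-collisions between the beams per unit time. For cross pairs $P_{ij}\sim m_im_j$, and $P_{12}=\epsilon m_1m_2$. For $s\le s_0$ we obtain
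\[
e^{-s}(m_1+m_2-m_3-m_4)\ge I(G(y_0))-Cc_0-o(1)\gtrsim1,
\]
if $c_0$ is small. Consequently $m_3+m_4\lesssim\exp(2s-ce^s)+D^{-9}$ on $[0,s_0]$, and $m_3+m_4\le D^{-8}$ on $[s_0,s_1]$. Returning to the equations for $m_1$ and $m_2$, we find
\begin{equation}\label{masses}
m_1,m_2\gtrsim e^s\ \text{ on }[0,s_0],\qquad\sum\|\Phi_{ij}\|_\infty m_im_j\lesssim N(s):=M+\epsilon e^{2s}\ \text{ on }[0,s_1].
\end{equation}

\textbf{Step 3: the size of $h$.} Let $h^\flat$ vanish at $s=0$ and solve
\[
(\partial_s+\cT)h^\flat=Q_e^+(g,g)+1_{|w_\perp|\ge D/10}\,Q_h^+(h,g).
\]
The second source is $O(e^sD^{-2.99})$. It lives on shells that characteristics cross in time $O(\Delta/D)$. Together with Lemma \ref{cross}, this gives $h^\flat\lesssim ND^{-3}$ everywhere and $h^\flat\le D^{-3.9}$ for $|w_\perp|\le D/5$. We have $Q_a^+(g,g)=0$. By (E1), \eqref{boot} and \eqref{nua}, the difference $u=h-h^\flat$ therefore satisfies
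\begin{equation}\label{u}
\cD u\le Q_a^+(u,F)+1_{|w_\perp|<D/10}\,Q_h^+(u,g)+Q_a^+(g,u+h^\flat)+CMND^{-3}.
\end{equation}
We compare $u$ with
\[
\bar u=C_1MND^{-3}(1+C_2\gamma W),\qquad\gamma(s)=\epsilon e^s\alpha^{-3},\qquad W=\Big\langle\frac d{\alpha M^3D}\Big\rangle^{-7/2}.
\]

First, $(\partial_s+\cT)(N\gamma W)\ge(N'/N-\frac32)N\gamma W$. If $\epsilon e^{2s}\ge10M$, then $N'/N\ge1.8$. Otherwise $\gamma\lesssim\alpha\sqrt M=o(1)$. In both cases $(\partial_s+\cT)\bar u\ge\frac14\bar u$.

Second, a jump of $B_a$ changes $\bar u$ by a factor $1+O(M^{-2})$, and a jump of $B_h$ changes it by a factor $1+O(D^{-0.9})$. By (E1), (E2) and \eqref{nua}, the first two terms on the right of \eqref{u}, evaluated at $\bar u$, are together at most $(\nu(F)+o(1))\bar u$.

Third, $Q_a^+(g,\cdot)$ evaluates its second argument where $d\gtrsim MD$. There $\gamma W\lesssim M^8\alpha^{1/2}=o(1)$. By (E2), $Q_a^+(g,\bar u+h^\flat)\le C\gamma W\,C_1MND^{-3}$.

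So $\bar u$ is a supersolution when $C_1,C_2$ are large. We conclude that
\begin{equation}\label{hbound}
h\lesssim M^4\epsilon^{-1}\alpha^{-3}D^{-3}.
\end{equation}
This improves \eqref{boot}. In view of \eqref{poly}, the solution exists on $[0,s_1]$ and all these bounds hold there.

\textbf{Step 4: absorption of the beams.} Let $\varphi_0$ be a cut-off that equals $1$ on $\{\frac14\le|x_\perp|\le2,\ |x_3|\le7\}$ and is supported in $\{\frac18\le|x_\perp|\le3,\ |x_3|\le8\}$. For $s\ge s_0-1$, put $\varphi=\varphi_0(e^{s_0-s}w_\perp/D,w_3/D)$. This function is constant along characteristics, and a jump of $B_a$ changes it by $O(\alpha M)$. By the symmetry in \eqref{canc}, the other collisions remove a mass $O(D^{-0.9}e^s)$ from $h^1$ per unit time. Hence
\[
\frac d{ds}\Big(e^{-s}\int h^1\varphi\Big)\ge e^{-s}\int Q_e^+(g,g)\varphi-C\alpha M^2 .
\]
On $[s_0-1,s_0]$ the first term is at least $e^{-s}\epsilon m_1m_2\gtrsim1$, by \eqref{masses}. Thus $\int h^1\varphi\gtrsim e^s$ on $[s_0,s_1]$. For $s\in[s_1-1,s_1]$ it follows that
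\[
\nu_a(F)\gtrsim\epsilon e^s\gtrsim M\quad\text{on the support of }g .
\]
After the first half of this interval, the mass of $g$ is at most $Ce^{s}e^{-cM}\le1$. During the second half we then have $\|S\|_\infty\lesssim\|g\|_\infty$. By \eqref{poly}, $\|g(s_1)\|_\infty\lesssim D^{13}e^{-cM}\le D^{-10}$.

\textbf{Step 5: later times.} At $s=s_1$, the whole of $F$ obeys the bound \eqref{hbound}. For $s\ge s_1$ write $F=F'+F''$. Both parts solve the linear equation $(\partial_s+\cT)u=Q(u,F)$, starting from $g+h^1$ and from $h^0$. Then $\|F'\|_1\lesssim e^s$. The norms $\|F\|_\infty$ and $\|F''\|_\infty$ have logarithmic derivatives at most $-1+\omega(s)$, where
\[
\omega=\|\tilde\nu(F)-\nu(F)\|_\infty\lesssim D^2\Delta\|F\|_\infty+\epsilon\alpha^2\Big(\min\{e^s,(MD)^3\|F\|_\infty\}+(MD)^3\|F''\|_\infty\Big).
\]
As long as $\int_{s_1}^s\omega\le1$, these norms decay like $e^{s_1-s}$, and therefore
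\[
\int_{s_1}^s\omega\lesssim o(1)+\epsilon\alpha^2\big(M\epsilon^{-1}\cdot M^7\epsilon^{-1}\alpha^{-3}\big)^{1/2}=o(1)+M^4\alpha^{1/2}=o(1).
\]
By continuity the decay holds for all $s\ge s_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $D$ large. Lemmas \ref{embed} and \ref{decay} give a global nonnegative orbit. It is positive on a ball of radius $10$ about $p_1$, and hence everywhere, as in Step 4 of the proof of Theorem \ref{T2}.

Let $l=\limsup_{|w|\to\infty}\sup_{|y|\le y_0}F\lesssim\delta$. Duhamel's formula and the finite range of the kernel give $l\lesssim(D^2\Delta+\epsilon M^3D^3)l^2=o(l)$. So $l=0$. The flow of \eqref{H} acts smoothly on $C_0$, and hence $y\mapsto F(y)\in C_0$ is smooth. Finally, $(y\partial_y+j+\cT)\partial_y^jF=\partial_y^jQ(F,F)$. Since $\|F(y)\|_\infty\to0$, induction on $j$ gives $\|\partial_y^jF(y)\|_\infty\to0$ as $|y|\to\infty$.
\end{proof}

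\section{Blow-up}\label{S4}
\subsection{The Self-Similar Profile}
With $\tau=T-t$, the function $\tau^{-1}\cF(x/\tau,v)$ solves the Boltzmann equation on $\R^3$ if and only if
\begin{equation}\label{prof}
\cF+(v+\xi)\cdot\nabla_\xi\cF=Q(\cF,\cF).
\end{equation}

\begin{theorem}\label{T4}
For all small $\varepsilon\ge0$ there is $q$ with $B_q\ge0$ such that \eqref{prof}, with the kernel $B_q$ plus $\varepsilon$ times the constant kernel, has a nonzero solution $\cF\ge0$ with $\br v^5\cF\in C_0(\R^6)$. The pair $(\br v^5\cF,q)$ depends continuously on $\varepsilon$. Moreover $\br v^4\cF\lesssim\br\xi^{-1/3}$, and $\cF>0$ if $\varepsilon>0$.
\end{theorem}
\begin{proof}
\textbf{Step 1: setting.} We first take $\varepsilon=0$. We work with functions invariant under the diagonal action of $O(3)$. For large $V$ we use the coordinates
\[
\xi=-(V+\sqrt V\,y)e_3,\qquad v=Ve_3+w .
\]
Put $\cF^{(j)}=V^{-j/2}(j+\xi\cdot\nabla_\xi)\cdots(1+\xi\cdot\nabla_\xi)\cF$. Up to the factor $V^{-j/2}$, this is the profile of the $j$th time derivative. We have
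\[
\cF^{(j+1)}=(1+y/\sqrt V)\partial_y\cF^{(j)}+(j+1)V^{-1/2}\cF^{(j)}.
\]
Let $Z_V$ be the space in which $\br{v/V^2}^5\cF^{(j)}\in C_0$ for $0\le j\le k$, with the sum of the supremum norms. The integer $k$ is large and independent of $V$. Define
\[
\cG_jS(\xi,v)=\int_0^\infty e^{-(1+j)s}S\big(-v+e^{-s}(\xi+v),v\big)\,ds .
\]
Equation \eqref{prof} reads $\cF=\cG_0Q(\cF,\cF)$. Since $\partial_t$ commutes with transport,
\begin{equation}\label{leib}
(\cG_0Q(\cF,h))^{(j)}=\cG_j\sum_i\binom jiQ(\cF^{(i)},h^{(j-i)}),\qquad\|\cG_j\|\le\frac1{1+j}.
\end{equation}
So $\cG_0Q$ is bounded on $Z_V$, uniformly in $V$.

Along the characteristic in $\cG_j$, and for bounded $(y,w,s)$, we have $|\xi|=V+e^{-s}\sqrt Vy+O(1)$ and $-\xi/|\xi|=e_3+(1-e^{-s})w_\perp/V+o(V^{-1})$. Rotate $\xi$ back to the axis. The characteristic then converges, locally uniformly, to $(e^{-s}y,e^{-s}w_\perp,w_3)$. This is the backward characteristic of $y\partial_y+\cT$.

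Let $\cF^\circ$ be the orbit $F(y,w)$ of Theorem \ref{T3}, cut off smoothly at $|(y,w)|\sim V^{1/4}$. Approximating the sources $\partial_y^jQ(F,F)\in C_0$ by compactly supported ones, we obtain $\cF^\circ-\cG_0Q(\cF^\circ,\cF^\circ)\to0$ in $Z_V$.

\textbf{Step 2: the linearization.} We take $(\cF,q)$ as the unknown and impose the normalizations on $(\cF|_{y=0},\frac12\partial_y^2\cF|_{y=0},q)$. Suppose that the linearization is not uniformly bounded below. Then there are $V\to\infty$ and $(h,\dot q)$ of norm one whose images tend to zero.

For $j<k$, the functions $h^{(j)}$ are locally equicontinuous in $y$. They are also asymptotically equicontinuous in $w$. To see this, move the term $h^{(j)}\nu(\cF^\circ)$ in \eqref{leib} into the propagator. The other terms are equicontinuous by \eqref{carl} and induction on $j$, and the integral over large $s$ is uniformly small. A subsequence thus converges locally, with $k-1$ derivatives in $y$, to a solution of
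\[
y\partial_yh=\cH'(F(y))h+\dot q\cdot\partial_q\cH(F(y)).
\]
The limit has $k$ bounded derivatives in $y$.

Let $h_j\in C_b$, $j<k$, be its Taylor coefficients at $y=0$. The triple $(h_0,h_2,\dot q)$ lies in the kernel in $(b)$ and satisfies the homogeneous normalizations, so it vanishes. By $(c)$ and induction, all $h_j$ vanish. Thus $\|h(y)\|_\infty\lesssim|y|^k$. Gronwall's inequality gives $\|h(y)\|_\infty\le(y/y')^C\|h(y')\|_\infty$ for $0<y'/y<1$, with $C$ independent of $k$. Taking $k>C$, we find that the limit is zero.

The functions $\cF^{\circ(i)}$ are uniformly small outside a compact set of $(y,w)$, and the kernel has finite range. So \eqref{leib} upgrades the local convergence to $h^{(j)}\to0$ in norm for $j<k$. For $j=k$ it gives $\|h^{(k)}\|\le C(1+k)^{-1}\|h^{(k)}\|+o(1)$, again with $C$ independent of $k$. This is a contradiction.

It remains to compute the index for fixed $V$. Multiply the collision term of the linearization by $t\in[0,1]$. On the compact set where this term evaluates $h$, the functions $h^{(j)}$, $j<k$, are equicontinuous in $y$. Hence the integral terms of order $j<k$ are compact, and the term of order $k$ is absorbed as above. So every bounded sequence with convergent image has a convergent subsequence. These operators are therefore semi-Fredholm for all $t$, and their index is that at $t=0$, namely zero.

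By (P2) we get a solution with $\cF-\cF^\circ\to0$ in $Z_V$ and $q\to q_0$. Fix $V$ large. The collision operator of the constant kernel is bounded for the weight $\br v^5$. The implicit function theorem therefore continues the solution to small $\varepsilon>0$.

\textbf{Step 3: sign and decay.} Since $F>0$, the set $\{\cF<0\}$ avoids any given compact set of $(y,w)$ once $V$ is large and $\varepsilon$ is small. So $|\cF|$ is as small as we like within the range of $B_q$ from this set. By (P3), $\|\cF_-\|\le\frac12\|\cF_-\|$ in the weighted supremum norm. Hence $\cF\ge0$.

Let $\varepsilon>0$. If $\cF>0$ on the product of an open set $O$ and a ball, then the gain term, and with it $\cF$, is positive on $O$ times the concentric ball enlarged by the factor $1.1$. Thus $\cF>0$ on $O\times\R^3$ for some $O$. Every $\xi$ is reached by a characteristic from this set. Repeating the argument near $\xi$ gives $\cF>0$ everywhere.

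Finally let $n(r)=\sup_{|\xi|\ge r,\,v}\br v^4\cF$, which tends to $0$. For $|v|\ge r/16$ use the weight $\br v^5$. For the other $v$, use Duhamel's formula over the time $\log4$. This gives
\[
n(r)\le\tfrac14n(r/8)+Cn(r/8)^2+C/r\le\tfrac12n(r/8)+C/r
\]
for large $r$. Therefore $n(r)\lesssim r^{-1/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use the variables $s=-\log\tau$ and $\xi=x/\tau$, and the norm $\|h\|=\|\br v^4h\|_\infty$.

\textbf{Step 1: the linear flow on $\R^6$.} Write the linearization of the rescaled equation at $\cF$, acting on $\br v^{-4}C_0$, as
\[
\cL=\cB_0+\cE+\cK,\qquad\cB_0=-1-(v+\xi)\cdot\nabla_\xi-\nu(\cF).
\]
Here $\cK$ is an integral operator in $v$ with a kernel $K(\xi,v,u)\in C_c(\R^9)$, and the remainder $\cE$ is local in $\xi$. By \eqref{carl} and $\cF\in C_0$, we can choose $\cK$ and then $\varepsilon>0$ so that $\|\cK\|$ stays bounded while $\cE$ is arbitrarily small, for both weights $\br v^4$ and $\br v^5$. We fix such a choice. With $\cB=\cB_0+\cE$, we have $\|e^{s\cB}\|\le e^{-3s/4}$ for both weights.

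We follow an argument of Vidav \cite{Vid}. For $s>0$, the substitution $u\mapsto-u+e^{-s}(\xi+u)$ shows that $\cK e^{s\cB_0}\cK$ has a continuous, compactly supported kernel in all variables. It is thus compact. Expand $e^{s\cL}$ in its Dyson series about $\cB_0$. The terms with two consecutive factors $\cK$ are compact. Any other term of order $n$ contains at least $(n-1)/2$ factors $\cE$, so these terms sum to $O(e^{-s/2})$. Hence the essential spectral radius of $e^{\cL}$ is at most $e^{-1/2}$.

Choose $c\in(0,\frac14)$ so that $e^\cL$ has no spectrum on the circle of radius $e^{-c}$. Let $\mathsf P$ be the finite rank spectral projection for the exterior of this circle. By density, there is a finite dimensional space $\mathcal V\subset C_c^\infty$ that $\mathsf P$ maps isomorphically onto its range. Given a source $S=O(e^{-cs})$, choose $h(0)\in\mathcal V$ with $\mathsf Ph(0)=-\int_0^\infty e^{-s\cL}\mathsf PS\,ds$. Then the solution of $\partial_sh=\cL h+S$ is $O(e^{-cs})$.

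We restate this using $k=\cK h+S$ and an initial time $s_0$. Consider functions supported in a fixed compact set containing the supports of all $\cK h$, with the norm $\sup_{s\ge s_0}e^{c(s-s_0)}\|k(s)\|$. On these, the map
\begin{equation}\label{volt}
(k,h_0)\longmapsto k-\cK\Big(e^{(s-s_0)\cB}h_0+\int_{s_0}^se^{(s-s')\cB}k(s')\,ds'\Big),\qquad h_0\in\mathcal V,
\end{equation}
has a bounded right inverse.

\textbf{Step 2: the torus.} Let $\chi_0(x)$ be a cut-off that equals $1$ near $0$ and is supported inside a period cell. We seek a solution
\[
f=\tau^{-1}\big(\chi_0(\tau\xi)\cF+h\big),\qquad \xi\in\tau^{-1}\T^3,\quad s\ge s_0\gg1.
\]
The equation for $h$ is
\begin{equation}\label{htor}
\partial_sh=(\cB_\T+\cK)h+Q(h,h)+\mathsf r,\qquad
\mathsf r=-\tau(v\cdot\nabla\chi_0)\cF+(\chi_0^2-\chi_0)Q(\cF,\cF),
\end{equation}
where $\cB_\T$ is $\cB$ with $\nu(\cF)$ and $\cE$ multiplied by $\chi_0$. By Theorem \ref{T4}, $\|\mathsf r\|\lesssim e^{-2s/3}$. The propagator $U(s,s')$ of $\cB_\T$ has norm at most $e^{-3(s-s')/4}$ for both weights.

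Let $k$ be supported in a fixed compact set, and put $u=(U(s,s')-e^{(s-s')\cB})k$. Let $\chi_1$ be a cut-off that equals $1$ near $0$ and is supported where $\chi_0=1$. Then $\chi_1(\tau\xi)u$ solves the equation for $\cB$ with zero data and the source $\tau(v\cdot\nabla\chi_1)u$. The bound on $u$ for the weight $\br v^5$ gives
\[
\|\cK u\|\lesssim e^{-s'}e^{-3(s-s')/4}\|k\| .
\]
So replacing $e^{(s-s')\cB}$ by $U(s,s')$ changes the map \eqref{volt} by $O(e^{-s_0})$, and the right inverse persists.

We conclude that for every datum $h_1$ and every source $S$ there is $h_0\in\mathcal V$, depending linearly on them, such that the solution of $\partial_sh=(\cB_\T+\cK)h+S$ with $h(s_0)=h_0+h_1$ satisfies
\[
\|h_0\|+\sup_se^{c(s-s_0)}\|h\|\lesssim\|h_1\|+\sup_se^{c(s-s_0)}\|S\|,
\]
uniformly for large $s_0$. By the contraction principle, for every small $h_1$ there is $h_0\in\mathcal V$ for which \eqref{htor} has a solution with this initial value and
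\[
\|h_0\|+\sup_se^{c(s-s_0)}\|h\|\lesssim\|h_1\|+e^{-2s_0/3}.
\]

\textbf{Step 3: the initial datum.} Choose $0\le\cF_1\in C_c^\infty(\R^6)$ with $\|\cF_1-\cF\|$ small. Then take $s_0$ large and $h_1=\cF_1-\chi_0\cF$. The elements of $\mathcal V$ are supported in a fixed compact set, on which $\cF$ has a positive lower bound. Hence $\cF_1+h_0\ge0$. With $T=e^{-s_0}$, the datum
\[
f_0(x,v)=T^{-1}(\cF_1+h_0)(x/T,v)
\]
is nonnegative, smooth and compactly supported. Its mass and energy are $O(T^2)$. Its solution satisfies $\br v^4f\lesssim\tau^{-1}$ on $[0,T)$, and $\tau f(t,\tau\xi,v)\to\cF(\xi,v)$ locally uniformly.

Multiplying $f$ by $\varepsilon$ divides the kernel by $\varepsilon$. This brings the kernel to the form $1+\mathbf B_1$, with $\mathbf B_1=2\varepsilon^{-1}B_q\sin\frac\vartheta2\in C_c^\infty$. The assertion about the density follows from $\cF>0$. So does the bound $\|f(t)\|_{L^2_vL^p_x}\gtrsim\tau^{-1+3/p}$. For $s>\frac12$, the space $H^s(\T^3)$ embeds into $L^p$ for some $p>3$, which completes the proof. \qed

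\end{document}
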